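# Re-entrant corners do not bind: a local identity for magnetic edge states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the magnetic Neumann Laplacian with constant field $B$ in the exterior of any convex set has no spectrum below the de Gennes energy $\Theta_0B$. In particular, non-convex sectors have no bound state. This settles the non-convex part of Bonnaillie's sector conjecture. The proof rests on a local sum-of-squares identity that replaces separation of variables. The identity also gives the exact binding energy of almost flat corners and a non-asymptotic Helffer–Morame lower bound. For magnetic steps, it proves the conjecture of Assaad, Kachmar and Persson-Sundqvist that the Ginzburg–Landau edge energy is one-dimensional. It also extends the Assaad–Kachmar band function theorem to all monotone sign-changing fields.

## 1. Known and new results

Let $\Omega\subsetneq\mathbb R^2$ be open, and let $A$ be locally Lipschitz on $\Omega$ with constant $\operatorname{curl}A=B>0$. Put
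$$D=\nabla-iA,\qquad Q(u)=\int_\Omega|Du|^2,\qquad H^1_A(\Omega)=\{u\in L^2:Du\in L^2\}.$$
The form $Q$ defines the magnetic Neumann Laplacian, and $\lambda(B,\Omega)$ denotes the bottom of its spectrum. We write $d(x)=\operatorname{dist}(x,\mathbb R^2\setminus\Omega)$.

For a half-plane, $\lambda=\Theta_0B$. Here $\Theta_0\approx0.59$ is the minimum over $\xi$ of the lowest Neumann eigenvalue of $-\partial_t^2+(t-\xi)^2$ on $\mathbb R_+$. We use the following standard facts [FH, §3.2]. The minimum is attained at $\xi_0=\sqrt{\Theta_0}<1$. The positive normalized ground state $f_0$ is a Schwartz function, and
$$\int_0^\infty(t-\xi_0)^3f_0^2\,dt=\frac{C_1}2,\qquad\text{where } C_1:=\frac{f_0(0)^2}3. \tag{1.1}$$

### Sectors

Let $S_\alpha=\{0<\theta<\alpha\}$ in polar coordinates, and $\mu(\alpha)=\lambda(1,S_\alpha)$. This number decides whether superconductivity appears at a corner before it appears on the smooth boundary [BF]. Bonnaillie [B] proved that the essential spectrum starts at $\Theta_0$. The following conjecture goes back to her work; see also [BDMV, BF, ELP].

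1. $\mu(\alpha)<\Theta_0$ for $\alpha<\pi$.
2. $\mu(\alpha)=\Theta_0$ for $\alpha\ge\pi$.
3. $\mu$ is increasing on $(0,\pi)$.

Part 1 was proved by Kachmar and Sundqvist [KS], after partial results in [J, B, ELP, BFKR]. For small $\delta>0$, [BFKR] gives $\mu(\pi-\delta)\le\Theta_0-\mathrm{const}\cdot\delta^2$. These are all trial-state arguments. Part 2 requires a sharp lower bound. The best bound I know of is the scaling estimate $\mu(\alpha)\ge\Theta_0\min(\alpha/\pi,\pi/\alpha)$, which follows from [B].

**Theorem 1.** Let $\Omega=\mathbb R^2\setminus K$ with $K$ nonempty, closed and convex. Then, for every $B>0$,
$$Q(u)>\Theta_0B\,\|u\|^2\qquad\text{for all }u\in H^1_A(\Omega)\setminus\{0\}.$$
In particular, for $\pi\le\alpha\le2\pi$ and $B=1$, the spectrum on $S_\alpha$ is $[\Theta_0,\infty)$, and $\Theta_0$ is not an eigenvalue.

Together with [KS], this shows that **a sector has a bound state if and only if $\alpha<\pi$.** The next theorem describes the transition at $\alpha=\pi$.

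**Theorem 2.** For $0<\alpha<\pi$, we have $\mu(\alpha)\ge\Theta_0-(1-\Theta_0)\cot^2(\alpha/2)$. Moreover,
$$\mu(\pi-\delta)=\Theta_0-\frac{C_1}{12\sqrt{\Theta_0}}\,\delta^2+o(\delta^2)\qquad(\delta\to0^+),$$
and $\mu$ is strictly increasing on some interval $(\pi-\delta_0,\pi]$.

I do not prove Part 3 on the whole of $(0,\pi)$.

### Curvature

For smooth bounded domains, Helffer and Morame [HM] proved
$$\lambda(B,\Omega)=\Theta_0B-C_1k_{\max}\sqrt B+o(\sqrt B)\qquad(B\to\infty),\tag{1.2}$$
where $k_{\max}$ is the maximal boundary curvature. Lower bounds valid for all $B$, in terms of the rolling radius, are given in [CLPS], but without the sharp constants. For the disc, a non-asymptotic two-term upper bound is proved in [LS].

Say that $\Omega$ has *rolling radius* $R$ if $d(x)+\operatorname{dist}(x,\{d\ge R\})=R$ whenever $0<d(x)<R$. This allows re-entrant corners.

**Theorem 3.** There is a universal constant $C$ with the following property. Let $\kappa,M\ge0$ and $r>0$, and suppose that $\Delta d\ge-\kappa-Md$ in the sense of distributions on $\{0<d<r\}$. Then, for all $B>0$,
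$$\lambda(B,\Omega)\ge\Theta_0B-C_1\kappa\sqrt B-C(\kappa^2+M+r^{-2}).$$
Consequently:

* (a) If $\Omega$ has rolling radius $R$, then $\lambda(B,\Omega)\ge\Theta_0B-C_1\sqrt B/R-7C/R^2$.
* (b) Formula (1.2) holds for bounded piecewise smooth domains whose corners all have angles in $(\pi,2\pi)$. Here $k_{\max}$ is the supremum of the curvature over the smooth arcs.

### Sign-changing fields

For a field $b(t)$, put $\mathcal A(t)=\int_0^tb$. Let $E_b(\xi)$ be the lowest eigenvalue associated with the form
$$q_\xi(w)=\int_{\mathbb R}w'^2+(\mathcal A-\xi)^2w^2 .$$
Uniqueness and non-degeneracy of the minimum of $E_b$ are known for:

* $b=\operatorname{sign}t$ [DH];
* $b=t$ [H], and $b=t^k$ with $k$ odd [HP];
* the steps $\sigma_a=\mathbf 1_{t>0}+a\mathbf 1_{t<0}$ with $-1<a<0$ [AK].

Those proofs use the explicit form of the field.

**Theorem 4.** Let $b:\mathbb R\to\mathbb R$ be nondecreasing and take both positive and negative values. Then $E_b$ has exactly one critical point, and it is a non-degenerate global minimum.

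Now let $b=\sigma_a$ with $-1\le a<0$. Put $\beta_a=\min E_b$ and $A=(0,\mathcal A(x_1))$. Define
$$\mathcal G_L(u)=\int_{\mathbb R\times(0,L)}|Du|^2-\gamma|u|^2+\frac\gamma2|u|^4,\qquad \mathcal E(\xi,w)=q_\xi(w)+\int_{\mathbb R}\Big(-\gamma w^2+\frac\gamma2w^4\Big),$$
where $u$ belongs to the closure of $C_c^\infty(\mathbb R\times(0,L))$ in $H^1_A$. Assaad, Kachmar and Persson-Sundqvist [AKP] showed that superconductivity along a magnetic step is governed by
$$\mathfrak e_a(1/\gamma)=\lim_{L\to\infty}(\gamma L)^{-1}\inf\mathcal G_L;$$
see also [AK, §4.4]. They conjectured that this limit equals $\gamma^{-1}\inf\mathcal E$. The symmetric case $a=-1$ reduces to the theorem of Correggi and Rougerie [CR].

**Theorem 5.** Let $-1\le a<0$ and $\beta_a<\gamma\le|a|$. Then $\mathcal E$ has a unique minimizer $(\xi_*,f)$ with $f\ge0$. Put $e_*=\mathcal E(\xi_*,f)$. For all admissible $u$,
$$\mathcal G_L(u)\ge Le_*+\frac\gamma2\int_{\mathbb R\times(0,L)}\big(|u|^2-f(x_1)^2\big)^2 .$$
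For $L\ge2$, we also have $\inf\mathcal G_L\le Le_*+C(a,\gamma)$. Hence $\mathfrak e_a(1/\gamma)=e_*/\gamma=-\frac12\int f^4$.

### Method

The functions $Yf^2$ and $(1-Y)f^2$ below are, up to sign conventions, the potential and cost functions of [CR]. For a straight edge, Lemma 6 is a form of their argument. The new ingredients are:

* a gauge-invariant version of that argument for an arbitrary distance function $d$, in which the geometry enters only through a term $X(d)\Delta d$;
* the positivity of $X$;
* a criterion for $|Y|<1$ that needs no explicit formula for the field.

## 2. The local identity

A *profile* on an open interval $I$ consists of a locally Lipschitz function $V$ with derivative $b=V'$, a continuous function $\Lambda$, and functions $f>0$ and $Y$ such that
$$-f''+V^2f=\Lambda f,\qquad (Yf^2)'=-2Vf^2 .$$
Put $g=-f'/f$ and $X=g-VY$. Differentiation gives
$$g'=g^2-V^2+\Lambda,\qquad Y'=2(gY-V),\qquad X'=g^2+V^2-2gVY-bY+\Lambda. \tag{2.1}$$
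With $h=(g-V)f=-f'-Vf$ and $\Phi'=V$, we also have
$$(e^{-\Phi}h)'=(\Lambda-b)fe^{-\Phi},\qquad \big((1-Y)f^2\big)'=-2fh. \tag{2.2}$$

Let $t:\Omega\to I$ be either $x_1$ or $d$; in the second case the profile is assumed smooth. In both cases $|\nabla t|=1$ a.e. Assume that $\operatorname{curl}A=b(t)$, and evaluate all profile functions at $t(x)$.

Write $\nabla^\perp=(-\partial_2,\partial_1)$, $n=\nabla t$ and $\tau=\nabla^\perp t$. For $u\in H^1_{\rm loc}(\Omega)$, set
$$\rho=|u|^2,\qquad j=\operatorname{Im}(\bar uDu),\qquad p=n\cdot Du+gu,\qquad q=\tau\cdot Du+iVu,$$
$$\mathcal R=|p|^2+|q|^2-2Y\operatorname{Im}(\bar pq).$$
Completing the square in either variable gives
$$\mathcal R\ge(1-Y^2)|p|^2,\qquad \mathcal R\ge(1-Y^2)|q|^2. \tag{2.3}$$

**Lemma 6.** For every Lipschitz $\eta$ with compact support in $\Omega$,
$$\int\eta\,(|Du|^2-\Lambda\rho)=\int\eta\,\mathcal R-\int\nabla t\cdot\nabla(\eta X\rho)+\int\big(X\rho\,\nabla t\cdot\nabla\eta-Y\,j\cdot\nabla^\perp\eta\big).$$

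*Proof.* Let $J=2\operatorname{Im}(\overline{D_1u}\,D_2u)$. Since $[D_1,D_2]=-ib$, we have $\operatorname{curl}j=J-b\rho$ for smooth $u$. By approximation,
$$\int\varphi\,(J-b\rho)=-\int j\cdot\nabla^\perp\varphi \tag{2.4}$$
for $u\in H^1_{\rm loc}$ and compactly supported Lipschitz $\varphi$.

The frame $(n,\tau)$ is orthonormal and positively oriented, so $J=2\operatorname{Im}(\overline{n\cdot Du}\;\tau\cdot Du)$. Using $\nabla\rho=2\operatorname{Re}(\bar uDu)$, we expand:
$$|p|^2+|q|^2=|Du|^2+g\,n\cdot\nabla\rho+2V\,\tau\cdot j+(g^2+V^2)\rho,$$
$$2\operatorname{Im}(\bar pq)=J+V\,n\cdot\nabla\rho+2g\,\tau\cdot j+2gV\rho .$$
By (2.1), it follows that almost everywhere
$$\mathcal R=|Du|^2-\Lambda\rho+\nabla t\cdot\nabla(X\rho)-\big[Y(J-b\rho)+Y'\,\tau\cdot j\big].$$
Multiply by $\eta$, integrate, and apply (2.4) with $\varphi=\eta Y$. ∎

## 3. The de Gennes profile

In Sections 3–5 we scale to $B=1$ and take
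$$I=(0,\infty),\quad V=t-\xi_0,\quad\Lambda=\Theta_0,\quad f=f_0,\quad Y:=g'=g^2-V^2+\Theta_0 .$$
Then $Y'=2(gY-V)$, so this is a profile. Since $f'(0)=0$ and $\xi_0^2=\Theta_0$, we have
$$g(0)=Y(0)=X(0)=0 .$$
Direct differentiation gives
$$X'=-VY',\qquad (Xf^2)'=2(\Theta_0-Y)f^2,\qquad (Y'f^2)'=-2(1-Y^2)f^2. \tag{3.1}$$

**Lemma 7.** The following hold on $(0,\infty)$.

1. $0<Y<1$ and $Y'>0$.
2. $X>0$, and $X$ lies between two positive multiples of $t/(1+t^2)$.
3. $X^2\le(1-\Theta_0)(1-Y^2)$.
4. $\int_0^\infty Xf^2=C_1$, and $\nu:=\int_0^\infty(1-Y^2)f^2=3C_1\xi_0$.
5. The function $\omega=f^{-2}\int_0^t(X-C_1)f^2$ satisfies $|\omega|\le C_2X$ for some constant $C_2$.

*Proof.* (1) The function $Yf^2=f'^2-(V^2-\Theta_0)f^2$ vanishes at $0$ and at $\infty$. Its derivative $-2Vf^2$ is first positive and then negative. Hence $Y>0$.

Take $\Phi=V^2/2$ in (2.2). Since $\Theta_0<1$, the function $e^{-\Phi}h$ decreases strictly to $0$. So $h>0$, that is, $g>V$. By (2.2) again, $(1-Y)f^2$ decreases strictly to $0$, so $Y<1$.

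Finally, $Y'f^2=-2Yff'-2Vf^2$ tends to $0$, and it is strictly decreasing by (3.1). Hence $Y'>0$.

(2) Since $g'=Y>0$ and $g(0)=0$, we have $g>0$. So $X=g-VY>0$ where $V\le0$. Where $V>0$, we have
$$X=(g-V)+V(1-Y)>0 .$$
At the origin, $X'(0)=2\Theta_0>0$.

It remains to consider large $t$. For $V>0$,
$$f(t)^2=2\int_t^\infty gf^2\ge2V(t)\int_t^\infty f^2. \tag{3.2}$$
From $g^2-V^2=Y-\Theta_0<1$ we get $g-V<1/(2V)$. Therefore
$$(1-Y)f^2=2\int_t^\infty(g-V)f^2\le \frac{f^2}{2V^2}.$$
Thus $X\le1/V$ and $Y\to1$. Also $X\ge g-V=(Y-\Theta_0)/(g+V)\sim(1-\Theta_0)/(2t)$.

(3) Let $H=(1-\Theta_0)Y-VX$. Clearly $H>0$ where $V\le0$. Where $V>0$, (3.1) gives
$$(Hf^2)'=-\big(X+2V(1-Y)\big)f^2<0 .$$
Since $Hf^2\to0$, we have $H>0$ there too. The function $(1-\Theta_0)(1-Y^2)-X^2$ has derivative $-2Y'H<0$ and tends to $0$ at infinity. So it is positive.

(4) We have $\int gf^2=f(0)^2/2=3C_1/2$. Integration by parts and (1.1) give $\int VYf^2=\int V^3f^2=C_1/2$. Subtracting gives the first formula. By (3.1), $\nu=Y'(0)f(0)^2/2=\xi_0f(0)^2$.

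(5) Near $0$, $\omega=O(t)$. By (4), $\omega=-f^{-2}\int_t^\infty(X-C_1)f^2$, which is $O(1/t)$ at infinity by (3.2). Now apply (2). ∎

Because $X$ and $Y$ vanish at $0$, Lemma 6 can be integrated up to the boundary without any regularity of $\partial\Omega$. Let $\zeta$ be Lipschitz and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put
$$\eta_k=\zeta(kd)\,\big(1-\zeta(|x|/k)\big).$$
These functions have compact support in $\Omega$ and increase to $1$. Since $X+Y\le C\min(d,1)$, the functions $(X+Y)|\nabla\eta_k|$ are uniformly bounded and tend to $0$ almost everywhere.

For $u\in H^1_A(\Omega)$, both $\rho$ and $j$ are integrable. Lemma 6 and dominated convergence therefore give, **for every open $\Omega\subsetneq\mathbb R^2$,**
$$Q(u)-\Theta_0\|u\|^2=\lim_{k\to\infty}\Big[\int\eta_k\mathcal R-\int\nabla d\cdot\nabla(\eta_kX\rho)\Big],\qquad\mathcal R\ge0. \tag{3.3}$$

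We shall use two further facts.

* If $\Delta d\ge W$ in distributions, with $W$ locally bounded, then $-\int\nabla d\cdot\nabla\varphi\ge\int W\varphi$ for all compactly supported $0\le\varphi\in W^{1,1}$. This follows by mollification.
* If $u$ vanishes on $\{d<\epsilon\}$ for some $\epsilon>0$, then (2.4) with $\varphi=\eta_k$ gives $\int J=\int\rho$. Since $J\le|Du|^2$, we obtain the usual bound
$$Q(u)\ge\|u\|^2. \tag{3.4}$$

## 4. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** The distance to a convex set is a convex function, so $\Delta d\ge0$. Since $X\ge0$, both terms in the bracket of (3.3) are nonnegative. Hence $Q(u)\ge\Theta_0\|u\|^2$.

Suppose that equality holds for some $u\ne0$. Then $\mathcal R=0$, so $p=q=0$ a.e. by (2.3). This gives $\nabla\rho=-2g\rho\nabla d$. Thus $\rho=c\,f(d)^2$ on each component of $\Omega$, with $c>0$ on some component $U$. Let $\ell(t)$ be the length of $U\cap\{d=t\}$.

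If $K$ is unbounded, this level set contains a boundary component of the unbounded convex set $\{d\le t\}$. So $\ell(t)=\infty$ for all $t>0$, and the coarea formula contradicts $u\in L^2$.

If $K$ is bounded, then $U=\Omega$, and Steiner's formula gives $\ell(t)=\ell_0+2\pi t$. The second term in (3.3) then tends to
$$-c\int_0^\infty(Xf^2)'\ell\,dt=2\pi c\,C_1>0,$$
which is again a contradiction.

For $\pi\le\alpha\le2\pi$, the complement of $S_\alpha$ is closed and convex, so the strict inequality applies. The half-plane operator has spectrum $[\Theta_0,\infty)$. Its compactly supported approximate eigenfunctions can be moved far along an edge of $S_\alpha$ by magnetic translations. Hence the spectrum on $S_\alpha$ contains $[\Theta_0,\infty)$. ∎

**Remarks.**

(i) In a re-entrant sector, $\Delta d=1/|x|$ on the fan $\pi/2<\theta<\alpha-\pi/2$, and $\Delta d=0$ elsewhere. So (3.3) gives the Hardy inequality
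$$Q(u)\ge\Theta_0\|u\|^2+\int_{\rm fan}\frac{X(|x|)}{|x|}|u|^2 .$$

(ii) The bound $\lambda\ge\Theta_0|B|$ also holds outside any closed convex set in $\mathbb R^3$, for any constant field. To see this, drop the derivative along the field and apply Theorem 1 on each orthogonal plane. On planes that miss the set, use the Landau bound.

**Proof of Theorem 3.** The statement is scale invariant, so let $B=1$. We may assume $\kappa\le1/C_2$, since otherwise the claimed bound is negative once $C\ge C_2^2$. Then $\tilde X=X+\kappa\omega$ satisfies $0\le\tilde X\le2X$.

First let $u$ vanish on $\{d>3r/4\}$. We have $\omega'-2g\omega=X-C_1$ and $n\cdot\nabla\rho=2\operatorname{Re}(\bar up)-2g\rho$. Hence
$$\nabla d\cdot\nabla(\omega\rho)=(X-C_1)\rho+2\omega\operatorname{Re}(\bar up).$$
Write $X=\tilde X-\kappa\omega$ in (3.3), and test the hypothesis on $\Delta d$ against $\eta_k\tilde X\rho\ge0$. The term containing $\omega\nabla\eta_k$ tends to $0$, because $|\omega|\le C_2X$. We get
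$$Q(u)-\Theta_0\|u\|^2\ge\limsup_k\int\eta_k\Big[\mathcal R+2\kappa\omega\operatorname{Re}(\bar up)-\big(C_1\kappa+\kappa^2\omega+Md\tilde X\big)\rho\Big].$$
By (2.3) and Lemma 7,
$$\mathcal R+2\kappa\omega\operatorname{Re}(\bar up)\ge-\frac{\kappa^2\omega^2}{1-Y^2}\rho\ge-C_2^2\kappa^2\rho .$$
The functions $\omega$ and $d\tilde X$ are bounded by universal constants. Therefore
$$Q(u)\ge\big(\Theta_0-C_1\kappa-C(\kappa^2+M)\big)\|u\|^2 .$$

For general $u$, choose functions $\chi_1,\chi_2$ of $d$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\le C/r$, such that $\chi_1=1$ for $d\le r/2$ and $\chi_1=0$ for $d\ge3r/4$. The IMS localization formula gives
$$Q(u)\ge Q(\chi_1u)+Q(\chi_2u)-Cr^{-2}\|u\|^2. \tag{4.1}$$
Apply the previous bound to $\chi_1u$, and (3.4) to $\chi_2u$. This proves the main inequality.

(a) The distance $\delta$ to any closed planar set satisfies $\Delta\delta\le1/\delta$ off that set, because $\delta^2-|x|^2$ is concave. Apply this to $\delta=\operatorname{dist}(\cdot,\{d\ge R\})=R-d$. For $0<d<R/2$ we get
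$$\Delta d\ge-\frac1{R-d}\ge-\frac1R-\frac{2d}{R^2}.$$
Now take $\kappa=1/R$, $M=2/R^2$ and $r=R/2$.

(b) For small $r$, the set $\{0<d<r\}$ consists of normal strips over the arcs and fans at the corners. The function $d$ is $C^1$ across their interfaces. In the fans, $\Delta d=1/d$. In the strips, with $k$ the curvature,
$$\Delta d=-\frac{k}{1-kd}\ge-k_{\max}-2\|k\|_\infty^2\,d .$$
A boundary point farthest from the origin is a smooth point of positive curvature, so $k_{\max}>0$. The main inequality now gives the lower bound in (1.2), with remainder $O(1)$.

The trial states of [HM] are localized near an arbitrary smooth boundary point $x$, and they give $\lambda\le\Theta_0B-C_1k(x)\sqrt B+o(\sqrt B)$. Taking the supremum of $k(x)$ gives the upper bound. ∎

## 5. Proof of Theorem 2

Let $c=\cot(\alpha/2)$. The bisector splits $S_\alpha$ into two halves. On each half, use $t=d$ and the coordinate $s$ along the adjacent edge. The half is then $\{t>0,\ s>ct\}$.

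The vector $\nabla t+c\nabla s$ is the same constant vector in both halves. Hence $-\int\nabla d\cdot\nabla\varphi=c\int\partial_s\varphi$ for compactly supported $\varphi\in W^{1,1}(S_\alpha)$. Thus (3.3) becomes
$$Q(u)-\Theta_0\|u\|^2=\int\mathcal R+c\int X\,\partial_s\rho. \tag{5.1}$$
Since $\partial_s\rho=\pm2\operatorname{Re}(\bar uq)$, (2.3) and Lemma 7(3) give
$$|X\partial_s\rho|\le2\sqrt{1-\Theta_0}\;|u|\,\mathcal R^{1/2}. \tag{5.2}$$
Completing the square proves $\mu\ge\Theta_0-(1-\Theta_0)c^2$.

**Upper bound as $c\to0$.** We use the reflection and phase matching of [BFKR, KS], with an additional phase $\epsilon g$. Place one half so that $(x_1,x_2)=(t,s)$, and use the gauge $A=(0,t)$ there. Put $\sigma=s-ct$ and $\epsilon=cC_1/\nu$, and define
$$u=f(t)\,e^{-\epsilon\sigma}e^{i(\xi_0s+\phi)},\qquad \phi=\epsilon g(t)(1-e^{-\sigma})+c\,(t^2/2-\xi_0t)\,e^{-\sigma}.$$
In the symmetric gauge this function is $e^{-ist/2}u$, which is real on the bisector $\sigma=0$. Reflection followed by complex conjugation therefore extends it to an element of $H^1_A(S_\alpha)$. The two halves contribute equally to (5.1).

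On one half, $\int\rho=1/(2\epsilon)$ and $\int X\partial_s\rho=-C_1$. Moreover,
$$p=(c\epsilon+i\partial_t\phi)u=(i\epsilon Y+r_1)u,\qquad q=(-\epsilon+i\partial_s\phi)u=(-\epsilon+r_2)u,$$
where $|r_1|+|r_2|\le Cc^2+Cc(1+t^2)e^{-\sigma}$. Hence $\int\mathcal R=\epsilon\nu/2+O(c^2)$ on that half, and
$$\mu-\Theta_0\le\epsilon^2\nu-2\epsilon cC_1+O(c^3)=-c^2C_1^2/\nu+O(c^3).$$

**Lower bound as $c\to0$.** Since $\mu<\Theta_0$, there is a normalized ground state $u$. By (5.1) and (5.2), $\int\mathcal R\le4c^2$. By (4.1) with $r=T$ and (3.4), we have $(1-\mu)\int_{d>T}\rho\le CT^{-2}$. Then (5.2) gives
$$c^{-1}\int_{d>T}|X\partial_s\rho|\le C/T. \tag{5.3}$$

On each half, labelled $\pm$, the function $v=|u|/f$ satisfies $f|\partial_sv|\le|q|$ and $f|\partial_tv|\le|p|$. For $y>0$, let $w^\pm(y,t)$ be $c^{-1/2}v$ evaluated at $s=ct+y/c$. By (2.3),
$$\sum_\pm\iint f^2(w^\pm)^2=1,\qquad\sum_\pm\iint(1-Y^2)f^2(\partial_yw^\pm)^2\le c^{-2}\int\mathcal R\le4,$$
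$$\sum_\pm\iint(1-Y^2)f^2(\partial_tw^\pm)^2=O(c^2).$$

Take any sequence $c\to0$. Along a subsequence, $w^\pm$ converges weakly in $H^1(\mathbb R_+\times(0,T))$ for every $T$. The limits $w_0^\pm$ depend only on $y$, and $\sum_\pm\|w_0^\pm\|_{L^2(\mathbb R_+)}^2\le1$. By compactness, the traces at $y=0$ converge in $L^2(0,T)$. Also,
$$c^{-1}\int_{d<T}X\partial_s\rho=-\sum_\pm\int_0^TXf^2\,w^\pm(0,t)^2\,dt .$$
Divide (5.1) by $c^2$ and use (5.3). Letting $c\to0$ and then $T\to\infty$ gives
$$\liminf\frac{\mu-\Theta_0}{c^2}\ge\sum_\pm\Big(\nu\|(w_0^\pm)'\|^2-C_1w_0^\pm(0)^2\Big)\ge-\frac{C_1^2}\nu .$$
The last step uses $w(0)^2\le2\|w\|\|w'\|$. Since $c\sim\delta/2$ and $\nu=3C_1\xi_0$, the expansion follows, with coefficient $c_*=C_1/(12\xi_0)$.

**Monotonicity.** We use the scaling of [B]. In the symmetric gauge, substitute $\theta=\alpha\vartheta$ and $r=\varrho/\sqrt\alpha$. This preserves area and turns $Q$ into $\alpha Q_1+\alpha^{-1}Q_2$, where the forms $Q_1,Q_2\ge0$ do not depend on $\alpha$. In particular, $\mu$ is continuous.

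Use the ground state at $\alpha=\pi-\delta$ as a trial state at $\alpha'$. For $\alpha,\alpha'\in[\pi/2,\pi)$ this gives
$$\mu(\alpha')\le\mu(\alpha)+m_\alpha(\alpha'-\alpha)+C(\alpha'-\alpha)^2,$$
where $m_\alpha$ is independent of $\alpha'$ and $C$ is universal.

Fix $z\in(0,1)$ with $Cz<c_*$, and take $\alpha'=\alpha+z\delta$. The expansion gives $\mu(\alpha')-\mu(\alpha)\ge c_*z\delta^2+o(\delta^2)$. Hence $m_\alpha>0$ for all small $\delta$, and so $\mu(\alpha')<\mu(\alpha)$ when $\alpha'$ is slightly smaller than $\alpha$. On a compact subinterval of $(\pi-\delta_0,\pi)$, the minimum of $\mu$ can therefore be attained only at the left endpoint. Together with continuity at $\pi$, this proves strict monotonicity. ∎

## 6. Sign-changing fields

**Lemma 8.** Let $V$ be locally Lipschitz on $\mathbb R$, with $b=V'$ and $V\to+\infty$ at $\pm\infty$. Let $\Lambda$ be bounded and continuous. Suppose that $f>0$ solves $-f''+V^2f=\Lambda f$, with $f,f',Vf\in L^2$ and $\int Vf^2=0$.

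Assume that each of $b-\Lambda$ and $b+\Lambda$ is $\le0$ to the left, and $\ge0$ to the right, of some point of $[-\infty,\infty]$. Then $Y=2f^{-2}\int_t^\infty Vf^2$ satisfies $|Y|\le1$. If neither of $b\pm\Lambda$ vanishes a.e. on a half-line, then $|Y|<1$.

Moreover, for all $k\in\mathbb R$ and all real $w\in H^1$ with $Vw\in L^2$,
$$\int w'^2+(V-k)^2w^2-\Lambda w^2\ \ge\ k^2\int(1-Y^2)w^2. \tag{6.1}$$

*Proof.* By (2.2), $e^{-\Phi}h$ is first nondecreasing and then nonincreasing; either phase may be empty. Its limit at $+\infty$ is $0$, because $h\in L^2$ and $e^{-\Phi}\to0$. Hence $h\le0$ to the left, and $h\ge0$ to the right, of some point of $[-\infty,\infty]$.

By (2.2) again, $G=(1-Y)f^2$ is first nondecreasing and then nonincreasing. It tends to $0$ at both ends, since $f\in H^1$ and $\int Vf^2=0$. So $G\ge0$.

If $G$ vanishes at a point, it vanishes on a half-line. On that half-line $h=0$, and therefore $b=\Lambda$ a.e.

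The reflection $t\mapsto-t$ preserves the hypotheses and replaces $Y(t)$ by $-Y(-t)$. This gives the corresponding lower bounds on $Y$.

For compactly supported $w$, integration by parts and (2.1) show that the left side of (6.1) equals
$$\int\big(w'+(g-kY)w\big)^2+k^2\int(1-Y^2)w^2 .$$
The general case follows by density. ∎

**Proof of Theorem 4.** The function $\mathcal A$ is convex and tends to $+\infty$ at both ends. Hence $E_b(\xi)$ is a simple isolated eigenvalue. Both it and its positive normalized eigenfunction $f_\xi$ depend analytically on $\xi$. With $V=\mathcal A-\xi$, we have $E_b'(\xi)=-2\int Vf_\xi^2$.

Put $b_*=\min(b(+\infty),-b(-\infty))\in(0,\infty]$. We first show that
$$\lim_{\xi\to-\infty}E_b=\infty,\qquad\liminf_{\xi\to+\infty}E_b\ge b_*,\qquad\inf E_b<b_*. \tag{6.2}$$
The first claim holds because $\mathcal A$ is bounded below. For the other two, we use the identities, valid for compactly supported $w$,
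$$q_\xi(w)=\int(w'\pm Vw)^2\pm\int bw^2. \tag{6.3}$$

Suppose that $\xi\to+\infty$ along a sequence on which $E_b$ is bounded. Then $f_\xi\to0$ in $L^2_{\rm loc}$. Take a fixed IMS partition whose two unbounded pieces are supported in $\{\pm t\ge T\}$ and whose derivatives have compact support. By (6.3), $\liminf E_b\ge\min(b(T),-b(-T))$. Letting $T\to\infty$ proves the second claim.

For the third claim we may assume, after a reflection, that $b_*=b(+\infty)<\infty$. Choose $t_0$ with $b(t_0)\le0$, and $L$ with $b_*L^2>1$. Take $\xi$ so large that $V<0$ on $[t_0-2L,t_0]$. Then $\psi=e^{-\Phi}$ is increasing on that interval and has Gaussian decay at $+\infty$.

Let $\chi$ vanish for $t\le t_0-2L$, equal $1$ for $t\ge t_0-L$, and be linear in between. Identity (6.3) extends to $\chi\psi$ and gives
$$q_\xi(\chi\psi)-b_*\|\chi\psi\|^2=\int\big(\chi'^2+(b-b_*)\chi^2\big)\psi^2\le\psi(t_0-L)^2\,(L^{-1}-b_*L)<0 .$$
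This proves (6.2). In particular, $E_b$ attains its minimum.

Now let $\xi$ be any critical point. Since $b$ is monotone, Lemma 8 applies with $f=f_\xi$ and the constant $\Lambda=E_b(\xi)$. Taking $w=f_{\xi+k}$ in (6.1) gives
$$E_b(\xi+k)\ge E_b(\xi)+k^2\int(1-Y^2)f_{\xi+k}^2 .$$
So $\xi$ is a global minimum, and $0<\Lambda<b_*$ by (6.2). Neither of $b\pm\Lambda$ can then vanish on a half-line, so $|Y|<1$. The displayed inequality now shows that the global minimum is unique. Letting $k\to0$ gives
$$E_b''(\xi)\ge2\int(1-Y^2)f_\xi^2>0 .$$
∎

**Proof of Theorem 5.** *Existence.* Since $\gamma>\beta_a$, we have $\inf\mathcal E<0$. Suppose that $\mathcal E(\xi,w)\le0$, and put $V=\mathcal A-\xi$. Then $\int V^2w^2\le\|w\|_2^2$. So at least three quarters of the mass of $w^2$ lies in $\{|V|\le2\}$, a set of measure at most $4+4/|a|$. By Cauchy–Schwarz, $\|w\|_2^4\le C\|w\|_4^4$. Hence, for some $c_0>0$ independent of $\xi$,
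$$\mathcal E(\xi,w)\ge(E_b(\xi)-\gamma)\|w\|_2^2+c_0\|w\|_2^4\ge-\frac{(\gamma-E_b(\xi))_+^2}{4c_0}.$$
By (6.2) and $\gamma\le|a|=b_*$, the right side tends to $0$ as $|\xi|\to\infty$. A minimizing sequence therefore has $\xi$ bounded and $w$ bounded in the form domain. That domain embeds compactly in $L^2$. So a minimizer $(\xi_*,f)$ exists, and we may take $f\ge0$.

*The profile.* With $V=\mathcal A-\xi_*$, the Euler–Lagrange equations are
$$-f''+V^2f=\Lambda f,\qquad\Lambda=\gamma(1-f^2),\qquad\int Vf^2=0 .$$
They give $e_*=-\frac\gamma2\int f^4$. Uniqueness for the ODE gives $f>0$, and evaluating the equation at a maximum of $f$ gives $f\le1$.

Hence $0\le\Lambda<|a|$. Both $\sigma_a-\Lambda$ and $\sigma_a+\Lambda$ are therefore negative for $t<0$ and positive for $t>0$. By Lemma 8, $|Y|<1$.

*Uniqueness.* By (6.1),
$$\mathcal E(\xi_*+k,w)\ge e_*+k^2\int(1-Y^2)w^2+\frac\gamma2\int(w^2-f^2)^2 .$$
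So any minimizer has $w^2=f^2$ and $k=0$.

*The two-dimensional bounds.* Let $u\in C_c^\infty(\mathbb R\times(0,L))$. Apply Lemma 6 with $t=x_1$ and $\eta=1$ near $\operatorname{supp}u$. Since $\int\partial_1(X\rho)=0$ and $\mathcal R\ge0$, we get $\int|Du|^2\ge\int\Lambda\rho$. This extends by density to all admissible $u$. Consequently,
$$\mathcal G_L(u)\ge\frac\gamma2\int(\rho^2-2f^2\rho)=Le_*+\frac\gamma2\int(\rho-f^2)^2 .$$

For the upper bound, take $u=\chi(x_2)f(x_1)e^{i\xi_*x_2}$ with $\chi=\min(1,x_2,L-x_2)$. Its energy is $(L-2)e_*$ plus a constant independent of $L$. ∎
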